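# When ε-nets are small: a characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every range space of bounded VC-dimension, we determine the worst-case growth of ε-nets, up to constant factors, in terms of the overlap of two random ranges. A range space has ε-nets of size $O(1/\varepsilon)$ if and only if its incidence graph does not contain induced, $C_4$-free, nearly regular subgraphs of arbitrarily large degree. In particular, it has linear nets if and only if its dual does. We also give one polynomial-time algorithm that attains the hitting set integrality gap of every range space up to an absolute constant, with or without costs. As an application, fat triangles do not admit linear ε-nets.

## 1. Introduction

Let $\Sigma=(X,\mathcal R)$ be a range space with a nonempty range. An *ε-net* for a finitely supported probability measure $P$ is a subset of its support that meets every range of measure at least $\varepsilon$. Let $f(\varepsilon)$ be the supremum over $P$ of the minimum size of an ε-net.

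A *subsystem* of $\Sigma$ is a family $\mathcal F$ of nonempty traces $R\cap V$ on a finite set $V\subseteq X$. Write $\tau(\mathcal F)$ for the minimum size of a hitting set and $\tau^*(\mathcal F)$ for its fractional relaxation. Normalizing a fractional hitting set shows that $f(\varepsilon)=\sup\{\tau(\mathcal F):\tau^*(\mathcal F)\le1/\varepsilon\}$. We study
$$g(M)=\sup_{1/M\le\varepsilon\le1}\varepsilon f(\varepsilon)=\sup\Big\{\frac{\tau(\mathcal F)}{\tau^*(\mathcal F)}:1\le\tau^*(\mathcal F)\le M\Big\}.$$
We say that $\Sigma$ has *linear nets* if $g$ is bounded. Let $g^*$ be the same function for the dual space, in which points and ranges exchange roles. A hereditary class of hypergraphs fits this setting by taking the disjoint union of its members.

Throughout, $C,c>0$ are absolute constants, logarithms are natural, and $d\ge1$ is an upper bound on the VC-dimension.

### Previous work

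The ε-net theorem gives $g(M)\le Cd\log(2M)$ [HW, KPW]. Since [MSW], many sufficient conditions for smaller nets have been found:

- small union complexity [CV, AES];
- sparse supports [PR];
- small shallow-cell complexity [V, CGKS, MDG];
- linear Zarankiewicz bounds [KS].

Kupavskii and Zhivotovskiy [KZ], asking when ε-nets are small, proposed the doubling constant as the governing parameter. Such counting parameters give only upper bounds. For example, the system of all pairs has doubling constant of order $\varepsilon^{-2}$, yet $g\le2$. Keller and Smorodinsky [KS, Problem 1.1] ask to determine all classes with linear nets.

Lower bounds have come from particular constructions [KPW, Al, PT, BSo, BSa, CXZ]. The most general one is due to Hoshen and Samotij [HS], who proved that $g(M)$ can have order $\log M$ for lines in the plane. Their theorem applies to nearly regular, uniform, linear hypergraphs on $n$ vertices with degree at least $C\log n$. To my knowledge, no matching general upper and lower bounds were known, even for deciding whether $g$ is bounded.

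### Results

Given $P$ and a distribution $\nu$ on ranges of measure at least $\varepsilon$, draw $R,R'$ independently from $\nu$ and set
$$Z=P(R\cap R')/\varepsilon.$$
By Cauchy–Schwarz, $\mathbb EZ\ge\varepsilon$. Define the *overlap exponent*
$$\theta(M)=\sup\big\{t:\ \mathbb E[Ze^{tZ}]\le8\varepsilon\ \text{ for some }\varepsilon\in[1/M,1],\ P\text{ and }\nu\big\}.$$
It is large when heavy ranges can cover the space evenly while meeting one another in small pieces.

**Theorem 1.** For every range space and every $M\ge1$,
$$g(M)\le Cd\,\theta(M)\qquad\text{and}\qquad\theta(M)\le C\,g(8M).$$

A *$k$-configuration* is a finite nonempty induced subgraph of the point–range incidence graph that has no 4-cycle and has all degrees in $[k,50k]$. It is an abstract, nearly regular point–line configuration. The next theorem solves the problem of [KS] for hereditary classes.

**Theorem 2.** For every range space $\Sigma$, the following are equivalent.

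1. $\Sigma$ has linear nets.
2. The dual of $\Sigma$ has linear nets.
3. For all sufficiently large $k$, $\Sigma$ contains no $k$-configuration.

**Theorem 3.** For every range space, $g^*(M)\le\exp\big(C\,g(320M)\big)$.

The exponential is necessary. Axis-parallel rectangles have $g=O(\log\log M)$ [AES] and $g^*=\Omega(\log M)$ [PT].

The standard hitting set algorithms [BG, ERS] need a procedure that *finds* small nets. We show that existence suffices. For costs $w:V\to(0,\infty)$, let $\tau_w$ and $\tau_w^*$ be the integral and fractional optimal costs. Let $\hat g$ be the supremum of $\tau_w/\tau^*_w$ over all nonempty subsystems and all costs.

**Theorem 4.** There is a single randomized polynomial-time algorithm with the following property. Given a nonempty subsystem $\mathcal F$ of any range space, and costs $w$, it finds a hitting set of expected cost at most $C\hat g\,\tau_w^*(\mathcal F)$. For unit costs, the expected size is at most $C\,g(8\tau^*)\,\tau^*$, where $\tau^*=\tau^*(\mathcal F)$. The algorithm is given nothing except $\mathcal F$ and $w$.

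For triangles of fixed fatness, the known bounds are $g=O(\log\log M)$ [AES] and $g^*=O(\log\log^*M)$ [ABES]. I know of no earlier superlinear lower bound. The *shadow* of a nonvertical segment is the set of points on or vertically above it. Let $\alpha$ denote the inverse Ackermann function.

**Theorem 5.** Shadows of segments have $g(M)=\Theta(\alpha(M))$ and $g^*(M)=\Theta(\log\alpha(M))$. Both lower bounds also hold for equilateral triangles of arbitrary size and orientation. Triangles of fixed fatness have $g(M)=O(\log^*M)$.

Thus hitting set and set cover for fat triangles both have unbounded integrality gap. For these shapes, taking distant translates of a subsystem gives $f(\varepsilon)\ge g(1/\varepsilon)/(2\varepsilon)$, so the bounds hold at every small $\varepsilon$.

**Method.** Sample points at rate $t$ times an optimal fractional hitting set, and delete the ranges that are hit. We show that $g$ is, up to absolute constants, the threshold rate at which this always halves $\tau^*$. Below the threshold, the surviving dual solutions supply the distribution $\nu$.

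## 2. Notation

Let $\mathcal F$ be a subsystem on $V$. Costs equal $1$ except in Section 3. We identify nonnegative vectors with measures. A *cover* is a vector $\mu\ge0$ with $\mu(R)\ge1$ for all $R\in\mathcal F$.

For $y\in\mathbb R_{\ge0}^{\mathcal F}$, put
$$|y|=\sum_Ry_R,\qquad\ell_y(x)=\sum_{R\ni x}y_R,\qquad a_y(x)=\min\{\ell_y(x),w_x\}.$$
We call $y$ a *packing* if $\ell_y\le w$. By LP duality, $\tau_w^*$ is the largest value of $|y|$ over packings.

Let $\mathcal F_A$ consist of the members of $\mathcal F$ disjoint from $A$. We say $y$ *avoids* $A$ if it is supported on $\mathcal F_A$. In that case $a_y$ vanishes on $A$.

A *Poisson sample* of intensity $\lambda$ contains each $x$ independently with probability $1-e^{-\lambda_x}$. It misses a set $R$ with probability $e^{-\lambda(R)}$.

If $Y\ge0$ has mean and variance at most $m$, then $Y\le2(Y-\mathbb EY)$ whenever $Y>2m$. Hence
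$$\mathbb E[Y^2\mathbf 1_{Y>2m}]\le4m,\qquad\mathbb E[Y\mathbf 1_{Y>2m}]\le2.\tag{1}$$

## 3. Small nets force random samples to shrink the LP

Fix $r>0$. For $A\subseteq V$ and $z\in\mathbb R^V_{\ge0}$, define
$$\Psi(A,z)=\max_{y\text{ avoids }A}\big(\langle a_y,z\rangle-r|y|\big).$$
The maximum is attained, and it is nonincreasing in $A$. Fix a maximizer for each pair $(A,z)$.

**Lemma 6.** Let $S$ contain each $x$ independently with probability $p_x$. Let $N=N(S)\subseteq S$ meet every $R\in\mathcal F$ with $|R\cap S|\ge r$. Then for every $L>0$,
$$\mathbb E\Psi(S,p/2)\le4L\,\mathbb Ew(N)+4e^{-L}\langle w,p\rangle.$$

At a single cost scale, the proof is a fractional form of the averaging and union bound of [HS], which is related to sample compression. Interpolating over scales prevents the many choices of cheap points from overwhelming the union bound.

*Proof.* Put $V_j=\{x:2^{j-1}<w_x\le2^j\}$. Subscripts such as $S_{\le j}$ denote restriction to the corresponding levels. Set
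$$z_j=\tfrac12p\,\mathbf 1_{V_{\le j}}+\mathbf 1_{S_{>j}},\qquad\Psi_j=\Psi(S_{\le j}\cup N_{>j},\,z_j).$$
For large $j$, $\Psi_j=\Psi(S,p/2)$. For very negative $j$, $\Psi_j=\Psi(N,\mathbf 1_S)=0$, because every $y$ avoiding $N$ satisfies
$$\langle a_y,\mathbf 1_S\rangle\le\sum_Ry_R|R\cap S|\le r|y|.$$

Fix $j$. For each $T\subseteq V_{\ge j}$, let $y^T$ be the maximizer for $\Psi(S_{<j}\cup T,z_j)$. For fixed $T$ it depends only on $S\setminus V_j$. Put
$$\Delta_T=\sum_{x\in V_j}2^{-j}a_{y^T}(x)\,\big(p_x/2-\mathbf 1_{x\in S}\big).$$
Since $N\subseteq S$, we have $\Psi_j\le\Psi(S_{<j}\cup N_{\ge j},z_j)$. The maximizer on the right is feasible for $\Psi_{j-1}$. Therefore
$$\Psi_j-\Psi_{j-1}\le2^j\Delta_{N_{\ge j}}.\tag{2}$$

The coefficients $2^{-j}a_{y^T}(x)$ in $\Delta_T$ lie in $[0,1]$ and vanish on $T$. Condition on all coordinates of $S$ outside $V_j\setminus T$. This determines both $y^T$ and the event $T\subseteq S$. Since $e^{-u}\le1-u/2$ on $[0,1]$, the conditional expectation of $e^{\Delta_T}$ is at most $1$. Thus
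$$\mathbb E\sum_{T\subseteq S_{\ge j}}e^{\Delta_T-L|T|}\le\prod_{x\in V_{\ge j}}(1+e^{-L}p_x)\le\exp\big(e^{-L}p(V_{\ge j})\big).$$
Keep only the term $T=N_{\ge j}$ and apply Jensen's inequality:
$$\mathbb E\Delta_{N_{\ge j}}\le L\,\mathbb E|N_{\ge j}|+e^{-L}p(V_{\ge j}).$$
Now sum (2) over $j$, using $\sum_{j\le i}2^j<4w_x$ for $x\in V_i$. ∎

For a cover $\mu$, define
$$\phi(A)=\max_{y\text{ avoids }A}\big(\langle a_y,\mu\rangle-|y|/2\big).$$
A packing $y$ satisfies $\langle a_y,\mu\rangle=\sum_Ry_R\mu(R)\ge|y|$. Hence
$$\tau_w^*(\mathcal F_A)\le2\phi(A).\tag{3}$$

**Proposition 7.** For each $\eta>0$ there is $C_\eta\ge1$ with the following property. Let $\mu$ be a cover of a nonempty subsystem, of cost $M=\langle w,\mu\rangle$. Let $\gamma=\hat g$, or let $\gamma=g(8M)$ if all costs are $1$. If $t\ge C_\eta\gamma$, then a Poisson sample $S$ of intensity $t\mu$ satisfies $\mathbb E\phi(S)\le\eta M$.

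*Proof.* Fix $L\ge1$, and put $h=t/(1+L)$ and $r=h/4$. Call $x$ *heavy* if $t\mu_x>L$. Set $p_x=0$ for heavy $x$, and $p_x=h\mu_x$ otherwise. Then
$$p_x\le\frac{t\mu_x}{1+t\mu_x}\le1-e^{-t\mu_x}.$$
So we may couple $S$ with a subset $S'$ that contains points independently with probabilities $p_x$. From the definitions,
$$\phi(S)\le\sum_{x\text{ heavy},\ x\notin S}w_x\mu_x+\frac2h\Psi(S',p/2).$$
The first term has expectation at most $e^{-L}M$.

Let $N\subseteq S'$ be a cheapest hitting set of $\{R\cap S':R\in\mathcal F,\ |R\cap S'|\ge r\}$. This subsystem has the cover $\mathbf 1_{S'}/r$, so $\mathbb Ew(N)\le4\hat gM$. For unit costs, this cover has size at most $8M$ when $|S'|\le2hM$. Otherwise we use $|N|\le|S'|$ and (1). This gives $\mathbb E|N|\le4g(8M)M+2$, where $M\ge1$. In either case, $\mathbb Ew(N)\le6\gamma M$.

Lemma 6 now yields
$$\mathbb E\phi(S)\le\big(9e^{-L}+48L(1+L)\gamma/t\big)M.$$
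Choose first $L$, and then $C_\eta$, sufficiently large. ∎

For unit costs, this proof uses only nets for uniform measures on finite sets. So all our lower bounds, and Theorem 2, remain valid if $f$ is defined using only such measures.

**Proof of Theorem 4.** While some range is not yet hit, perform the following phase.

1. Compute an optimal cover $\mu$ of the remaining ranges. Let $M$ be its cost.
2. For $t=1,2,4,\dots$, add each $x$ to the output independently with probability $\min\{1,t\mu_x\}$, and delete the ranges that are hit. End the phase as soon as the remaining LP value is at most $M/2$.

Every range has a point with $\mu_x\ge1/|V|$, so a phase ends by the first round with $t\ge|V|$. Each phase adds a new point, so there are at most $|V|$ phases. The running time is therefore polynomial.

A round costs at most $tM$ in expectation. Its sample can be coupled to contain a Poisson sample of intensity $t\mu$. By Proposition 7, (3) and Markov's inequality, each round with $t\ge C_{1/16}\gamma$ ends the phase with conditional probability at least $3/4$. So a phase costs $O(\gamma M)$ in expectation. The values of $M$ decrease geometrically, and $g$ is monotone. Summing over phases proves both bounds. ∎

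## 4. Lower bounds

The case $K=8$ of the next proposition is the second inequality of Theorem 1.

**Proposition 8.** If $\mathbb E[Ze^{tZ}]\le K\varepsilon$ for some $P$, $\nu$ and $t>0$, then $g(8/\varepsilon)\ge c_Kt$, where $c_K>0$ depends only on $K$.

*Proof.* Put $M=1/\varepsilon$ and $\mu=MP$. Let $\mathcal F$ consist of the traces, on the support of $P$, of the ranges used by $\nu$. Then $\mu$ is a cover of size $M$. For a Poisson sample $S$ of intensity $t\mu$, set
$$y_R=\frac MK\,\nu(R)\,e^{t\mu(R)}\,\mathbf 1_{R\cap S=\emptyset}.$$
This vector avoids $S$, and
$$\mathbb E|y|=\frac MK,\qquad\mathbb E\sum_x\mu_x\ell_y(x)^2=\frac{M^2}{K^2}\,\mathbb E[Ze^{tZ}]\le\frac MK.$$
Using $\min\{\ell,1\}\ge\ell-\ell^2/4$ and $\langle\ell_y,\mu\rangle\ge|y|$, we get
$$\mathbb E\phi(S)\ge\frac{M}{2K}-\frac{M}{4K}=\frac M{4K}.$$
Proposition 7 with $\eta=1/(5K)$ forces $t<C_\eta\, g(8M)$. ∎

**Corollary 9.** Consider $n$ points and $m$ ranges of $\Sigma$, and put $D=km/n$. Suppose that

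- each range contains between $k$ and $Ak$ of the points;
- each point lies in at most $AD$ of the ranges;
- two ranges share at most one of the points.

Then $g(8n/k)\ge c_A\min\{k,\log D\}$, where $c_A>0$ depends only on $A$.

*Proof.* Assume $D>1$. Take $P$ and $\nu$ uniform, $\varepsilon=k/n$, and $t=\min\{k,(\log D)/A\}$. The event $R=R'$ contributes at most $Ae^{At}/m\le A\varepsilon$ to $\mathbb E[Ze^{tZ}]$. Otherwise $tZ\le1$, and the contribution is at most
$$e\,\mathbb EZ\le e\,(n/k)(AD/m)^2=eA^2\varepsilon.$$
Apply Proposition 8. ∎

For example, put $q=2^k$, and take the points $[k]\times[2kq]$ and the lines $y=ax+b$ with $a\in[q]$ and $b\in[kq]$. This recovers the bound of [HS] for lines. Corollary 9 needs no lower bound on $D$ in terms of $n$, which is essential for Theorems 2, 3 and 5.

## 5. Upper bounds

We use the ε-net theorem in the following form [HW, KPW; see KZ, §1.1]. With probability at least $1-\delta$, a sample of $n$ independent points meets every range of probability at least $C(d\log(e+n/d)+\log(1/\delta))/n$.

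Let $S$ be a Poisson sample of intensity $\lambda$, let $B\subseteq V$, and let $u\ge1$. With probability at least $1-e^{-u}$, every range missing $S$ satisfies
$$\lambda(R\cap B)\le C\big(d\log(e+\lambda(B)/d)+u\big).\tag{4}$$
Indeed, this is trivial if $\lambda(B)\le16u$. Otherwise, generate $S\cap B$ by a Poisson number of independent draws. There are at least $\lambda(B)/2$ draws except with probability $e^{-\lambda(B)/8}\le e^{-u}/2$, and the theorem applies with $\delta=e^{-u}/2$.

The next lemma says that two independently trained consistent classifiers have nearly disjoint error regions. This phenomenon and the dyadic argument come from the analysis of majority-of-three learning [AHLZ]; see also [RZ]. We prove the form that we need.

**Lemma 10.** Let $S$ be a Poisson sample of intensity $\lambda$. Let $R$ be a random member of $\mathcal F\cup\{\emptyset\}$ that is always disjoint from $S$. If $R'$ is an independent copy of $R$, then
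$$\mathbb E\exp\big(\lambda(R\cap R')/(C_1d)\big)\le2$$
for an absolute constant $C_1$.

*Proof.* Let $q(x)=\Pr(x\in R)$. For $j\ge1$, put $B_j=\{x:q(x)\ge2^{-j}\}$ and $W_j=\lambda(R\cap B_j)$. Integrating (4) gives
$$2^{-j}\lambda(B_j)\le\mathbb EW_j\le Cd\log(e+\lambda(B_j)/d).$$
This implies $\log(e+\lambda(B_j)/d)\le Cj$. Consequently,
$$\mathbb EW_j\le Cdj,\qquad\Pr(W_j>Cdj)\le2^{-j}.$$
By independence,
$$\mathbb E\lambda\big((R\cap R')\setminus B_j\big)=\sum_{x\notin B_j}\lambda_xq(x)^2\le\sum_{i\ge j}2^{-i}\,\mathbb EW_{i+1}\le Cdj\,2^{-j}.$$
Markov's inequality and the tail bound for $W_j$ now give $\Pr(\lambda(R\cap R')>Cdj)\le2^{1-j}$ for all $j\ge1$. Integrating this tail proves the lemma. ∎

**Proposition 11.** Suppose $d<\infty$. Let $M_0\ge1$ and $s=g(M_0)/(3C_1d)$. There is a subsystem with a cover $\mu$ of size $M\in[1,M_0]$ and a packing $y$ such that $M/2\le|y|\le M$ and
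$$\sum_{R,R'}y_Ry_{R'}\,\mu(R\cap R')\big(e^{s\mu(R\cap R')}-1\big)\le M.\tag{5}$$
In particular,
$$\sum_{R,R'}y_Ry_{R'}\,\mu(R\cap R')^2\le M/s.\tag{6}$$

*Proof.* Put $t=g(M_0)/3$. Choose a subsystem with $\tau^*\le M_0$ and $\tau/\tau^*>2t$. Among its nonempty subfamilies, let $\mathcal F$ maximize $\rho=\tau/\tau^*$. Let $\mu$ be an optimal cover of $\mathcal F$, of size $M$.

For a Poisson sample $S$ of intensity $t\mu$, maximality gives
$$\rho M=\tau(\mathcal F)\le\mathbb E|S|+\mathbb E\tau(\mathcal F_S)\le tM+\rho\,\mathbb E\tau^*(\mathcal F_S).$$
Hence $\mathbb E\tau^*(\mathcal F_S)\ge M/2$. Let $y^S$ be an optimal packing of $\mathcal F_S$, and put $y=\mathbb Ey^S$. Then $y$ is a packing with $M/2\le|y|\le M$.

Fix $x$. Given $S$, choose each range $R\ni x$ with probability $y^S_R$, and choose $\emptyset$ with the remaining probability. Lemma 10 gives
$$\sum_{R,R'\ni x}y_Ry_{R'}\big(e^{s\mu(R\cap R')}-1\big)\le1.$$
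Multiply by $\mu_x$ and sum over $x$ to get (5). Then (6) follows from $e^u-1\ge u$. ∎

**Proof of Theorem 1.** It remains to prove the first inequality, for finite $d$. In Proposition 11,
$$\sum_{R,R'}y_Ry_{R'}\,\mu(R\cap R')=\sum_x\mu_x\ell_y(x)^2\le M.$$
Take $\varepsilon=1/M$, $P=\mu/M$ and $\nu=y/|y|$. Adding (5) gives $\mathbb E[Ze^{sZ}]\le2M/|y|^2\le8\varepsilon$. So $\theta(M_0)\ge s$. ∎

## 6. Forbidden configurations and duality

A $k$-configuration with $n$ points has at least $n/50$ ranges. So Corollary 9 applies with $A=2500$ and $D\ge k/50$. For $k\ge2500$, the presence of such a configuration therefore implies
$$g(8n/k)\ge c\log k.\tag{7}$$
We now prove a converse.

**Proposition 12.** There are absolute constants $C_2$ and $k_0\ge2500$ with the following property. If $k\ge k_0$ is an integer, $d<\infty$ and $g(M_0)\ge C_2dk^3$, then $\Sigma$ contains a $k$-configuration with at most $40kM_0$ points and ranges in total.

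*Proof.* Put $a=10k$ and apply Proposition 11. For large $C_2$ we have $s\ge1000a^3$.

Since $\sum_Ry_R\mu(R)\le M$, the ranges with $\mu(R)>4$ have total $y$-weight at most $M/4$. Set their weights to zero. Inequality (6) still holds, and now $I:=\sum_Ry_R\mu(R)\ge M/4$.

Independently take $\mathrm{Poisson}(a\mu_x)$ copies of each point $x$ and $\mathrm{Poisson}(ay_R)$ copies of each range $R$. Let $G$ be their incidence graph. Its number of vertices is Poisson with mean at most $2aM$, and its expected number of edges is $a^2I$. We delete vertices in three steps.

1. *Delete all vertices of degree greater than $5a$.* A size-biased Poisson variable is one plus a Poisson variable with the original mean. So, seen from an edge, each endpoint has a Poisson number of other neighbours, with mean at most $4a$. For large $k_0$, the expected number of edges lost is at most $2a^2I\Pr(\mathrm{Poisson}(4a)\ge5a)\le a^2I/10$.

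2. *Delete a vertex from each remaining 4-cycle.* By the factorial moments of the Poisson distribution and (6), $G$ has at most $a^4M/s$ four-cycles in expectation. The expected loss is at most $5a^5M/s\le a^2M/200$ edges.

3. *If $G$ had more than $4aM$ vertices, delete everything.* By (1), the expected loss is at most $10a\le a^2M/100$ edges.

The remaining graph $G'$ satisfies
$$\mathbb E\,e(G')\ge0.21a^2M>k\,\mathbb E\,v(G').$$
Choose an outcome with $e(G')>k\,v(G')$. Repeatedly deleting vertices of degree less than $k$ leaves a nonempty graph. It has no 4-cycle, its degrees lie in $[k,50k]$, and it has at most $40kM$ vertices.

Two surviving copies of one point, or of one range, would have two common neighbours and so create a 4-cycle. Hence this graph is an induced subgraph of the incidence graph of $\Sigma$. ∎

**Proof of Theorem 2.** Condition 1 implies condition 3 by (7). Assume condition 3. The VC-dimension is finite, since otherwise $\Sigma$ would contain every finite projective plane as a configuration. Proposition 12 then bounds $g$. So conditions 1 and 3 are equivalent. Condition 3 is self-dual, so it is also equivalent to condition 2. ∎

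**Proof of Theorem 3.** Assume $\gamma=g(320M)$ is finite. A $\frac12$-net for the uniform measure on a shattered set contains more than half of that set. So the VC-dimension is at most $4g(2)\le4\gamma$. By Assouad's bound [As], the dual VC-dimension is at most $d^*=2^{4\gamma+1}$.

Let $k=\lceil e^{C'\gamma}\rceil$, with the absolute constant $C'$ so large that $k\ge k_0$ and the right side of (7) exceeds $\gamma$. Suppose $g^*(M)\ge C_2d^*k^3$. Proposition 12, applied to the dual, gives a $k$-configuration with at most $40kM$ vertices. It is also a configuration in $\Sigma$, which contradicts (7). Therefore $g^*(M)<C_2d^*k^3\le e^{C\gamma}$. ∎

## 7. Segments and fat triangles

### Upper bounds

The following criterion is in the spirit of [PR].

**Proposition 13.** Let $\psi\ge1$ be nondecreasing. Suppose that, among any $m$ ranges, at most $m\psi(m)$ pairs have a common point lying in none of the other $m-2$ ranges. Then $g(M_0)\le Cd\,\psi(2M_0)$.

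*Proof.* Apply Proposition 11, and take $\mathrm{Poisson}(y_R)$ copies of each range independently. Let $W$ be the $\mu$-measure of the points lying in exactly two copies. Since $\ell_y\le1$ and $\langle\ell_y,\mu\rangle\ge M/2$, Cauchy–Schwarz gives
$$\mathbb EW=\tfrac12\sum_x\mu_x\ell_y(x)^2e^{-\ell_y(x)}\ge M/(8e).$$

Let $Q$ count the pairs of copies that arise from these points. If there are $m$ copies, then $Q\le m^2$. Also $Q\le m\psi(m)+m$, where the last term accounts for two copies of one range. By (1), $\mathbb EQ\le6M\psi(2M)$.

Let $T$ be the sum of $\mu(R\cap R')^2$ over all pairs of copies. Then $\mathbb ET\le M/s$ by (6), and $W\le\sqrt{QT}$. Hence
$$(M/8e)^2\le\mathbb EQ\cdot\mathbb ET\le6M^2\psi(2M)/s,$$
which gives the required bound on $s$. ∎

The union of $m$ shadows has complexity $O(m\alpha(m))$ [HaS]. The union of $m$ triangles of fixed fatness has complexity $O(m\log^*m)$ [ABES]. By the Clarkson–Shor theorem [CS], the same bounds hold for the number of cells of depth at most two.

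Both families have bounded VC-dimension, so Proposition 13 gives the upper bounds on $g$ in Theorem 5. The bound $g^*=O(\log\alpha(M))$ is an instance of the known theorem that union complexity $m\psi(m)$ gives dual nets of size $O(\varepsilon^{-1}\log\psi(1/\varepsilon))$ [AES, CGKS].

### Lower bounds

Define $A_1(n)=2n$, and let $A_j(n)$ be the $n$-fold iterate of $A_{j-1}$ applied to $1$. Put $\alpha(n)=\min\{j:A_j(j)\ge n\}$.

**Lemma 14.** For each $k\ge2$, there is a nonempty family of at most $A_{k+3}(k+3)$ shadows and a finite set of points such that:

- each shadow contains exactly $k$ of the points, all in its interior;
- each point lies in exactly $2^k$ shadows;
- two shadows share at most one of the points.

*Proof.* We adapt the fan recursion of Wiernik and Sharir [WS], as simplified by Shor (see [M, Chapter 7]), so that it produces regular configurations.

Put $D=2^k$. A *$(j,m,\Lambda)$-gadget* consists of finitely many *apexes*, a *fan* of $m$ segments with left endpoint at each apex, and finitely many *marked points*. We require:

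(a) Each shadow contains exactly $j$ marked points, all in its interior. Each marked point lies in exactly $D$ shadows.

(b) Two shadows share at most one marked point, and none if they belong to the same fan.

(c) An apex lies in no shadow of another fan. Its abscissa differs from those of all other apexes and all marked points.

(d) The slopes $\sigma_1<\dots<\sigma_m$ of each fan satisfy $\sigma_{i+1}-\sigma_1\ge\Lambda(\sigma_i-\sigma_1)$.

For every $\Lambda\ge1$ we construct a gadget with $F(j,m)$ apexes, where, for $j,m\ge1$,
$$F(0,m)=1,\qquad F(j,0)=D,\qquad F(j,m)=b\,F(j-1,b)\ \text{ with }b=F(j,m-1).$$
The base cases are a single fan and $D$ bare apexes, with no marked points. Note that $D$ divides $b$.

For the inductive step, take a $(j,m-1,\Lambda)$-gadget $H$ with $b$ apexes. Stretch it horizontally so that their abscissae $u_1<\dots<u_b$ have gaps at least $1$. Put $\Lambda^*=3(u_b-u_1+1)$, and take a $(j-1,b,\Lambda^*)$-gadget $H^*$. We replace each apex of $H^*$ by a small cluster.

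*One cluster.* Use coordinates, obtained by a translation and a vertical shear, in which the apex is the origin and its fan has slopes $0=\sigma_1<\dots<\sigma_b$. Take the image of $H$ under
$$(x,y)\mapsto(\eta x,\ -x+\eta y),\qquad\eta>0.$$
This map preserves shadows and subtracts $1/\eta$ from every slope. From the $i$th apex of the copy, draw a ray to the right with slope $\sigma_i$. Add the marked points
$$q_l=\Big(\frac1{3\sigma_l},\ \frac23-u_{l-D+1}\Big),\qquad l=D,2D,\dots,b.$$
As $\eta\to0$, the height of ray $i$ at the abscissa of $q_l$ tends to $-u_i+\sigma_i/(3\sigma_l)$. This limit is

- at least $1-u_{l-D+1}$ if $i\le l-D$;
- at most $\frac13-u_{l-D+1}$ if $l-D<i\le l$;
- at least $-u_b+\Lambda^*/3=1-u_1$ if $i>l$.

So for small $\eta$, the point $q_l$ is strictly above the $D$ rays with $l-D<i\le l$ and strictly below the others. It also lies to the right of the whole copy of $H$.

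For small $\eta$, every line joining an apex of the copy to another apex or marked point of the copy has negative slope. Hence the shadow of a ray contains none of these points except its own apex. Adding the slope $\sigma_i$ to the $i$th fan also preserves (d), since the old slopes tend to $-\infty$ with fixed differences. Fix such an $\eta$.

*Assembly.* Shrink each cluster, including its points $q_l$, towards the corresponding apex of $H^*$. Translate the $i$th segment of that fan to start at the $i$th apex of the cluster, and assign it to the fan there. It now runs along ray $i$. Discard the old apexes and keep all marked points.

Make the clusters sufficiently small. Properties (a) and (c) of $H^*$ then ensure that:

- the old marked points keep their incidences with the translated segments;
- each cluster avoids the shadows of the segments from all other old fans;
- the horizontal extent of a cluster contains no old marked point and meets that of no other cluster.

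Each translated segment gains exactly one marked point, namely one of the $q_l$. The segments of the copies of $H$ gain none. This proves (a).

Two translated segments acquire a common point only if they came from the same old fan, where they shared none. A translated segment shares no marked point with a segment from a copy of $H$. This proves (b). Properties (c) and (d) were arranged above.

*Size.* We claim that $F(j,m)\le A_{j+2}(2m+D)$. This is clear for $j=0$. For $i\ge2$ we have $A_i(n+1)\ge2A_i(n)$ and $A_i(n)\ge2^n$. Since $b\ge D\ge4$, induction on $j$ gives
$$F(j,m)\le b\,A_{j+1}(3b)\le A_{j+1}(4b)\le A_{j+1}(A_{j+1}(b)).$$
Iterating from $F(j,0)=D\le A_{j+2}(D)$ proves the claim. So a $(k,1,1)$-gadget has at most $A_{k+2}(2^k+2)\le A_{k+3}(k+3)$ segments. ∎

**Proof of Theorem 5.** Only the lower bounds remain. Let the configuration of Lemma 14 have $n$ shadows. Apply Corollary 9 with $A=1$ to it and to its dual:
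$$g(8n/2^k)\ge ck,\qquad g^*(8n/2^k)\ge c\log k.$$
Since $n\le A_{k+3}(k+3)$, monotonicity gives $g(M)=\Omega(\alpha(M))$ and $g^*(M)=\Omega(\log\alpha(M))$.

To obtain triangles, compress the configuration vertically and erect an equilateral triangle on the upper side of each segment. A marked point in a shadow approaches an interior point of the base from above, so it eventually lies in the triangle. Any other marked point is below the base or outside its closed horizontal extent, so it eventually lies outside the triangle. Under sufficiently strong compression the incidence graph is therefore unchanged, and the same lower bounds follow. ∎
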